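\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\sym}{\mathfrak{S}}
\newcommand{\eu}{\mathfrak{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\spn}[1]{\langle #1\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Vanishing Euler classes]{Vanishing Euler classes for an exponentially improved lower bound of the Gr\"unbaum--Hadwiger--Ramos problem}
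\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Delta(j,k)$ be the least dimension in which any $j$ masses can be cut into $2^k$ equal parts by $k$ hyperplanes. We prove that there is a constant $c>0$ such that
\[
\Delta(j,k)\ \geq\ \tfrac{2^k-1}{k}\,j+2^{ck}
\]
for all large $k$ and all $j\geq1$. Thus, once there are enough hyperplanes, the formula conjectured by Ramos fails for every number of masses, and already for a single mass its error is exponential in $k$. Counterexamples were previously known for $k=2$ (Frick) and for $(j,k)=(1,4)$ (Sober\'on).

We first show that the stable Euler class of the test representation vanishes exponentially far beyond the dimension count. We then convert the resulting equivariant map without zeros into the test map of actual masses.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The real functions of mean zero on the vertices of the cube $[-1,1]^k$ form a representation $U_k$ of its symmetry group $\sym_k^\pm=(\Z/2)^k\rtimes\sym_k$. A basis is given by the monomials $\chi_S=\prod_{i\in S}z_i$ for $\emptyset\neq S\subseteq[k]$, which the group permutes up to sign. Let $U_k^{\geq3}$ be spanned by the monomials with $|S|\geq3$, and put
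\[
\Xi=U_k^{\geq3}\oplus U_k^{\oplus(j-1)}.
\]
The group $\sym_k^\pm$ acts freely on the Stiefel manifold $V_{d,k}$ of orthonormal $k$-frames in $\R^d$. We call
\[
e:=\dim V_{d,k}-\dim\Xi=kd-(2^k-1)j
\]
the \emph{excess}. For $e<0$ a generic equivariant map $V_{d,k}\to\Xi$ has no zero. For $e\geq0$ one might expect topology to force zeros. In an exponentially long range it does not.

\begin{theorem}\label{Thm:Map}
There are $c>0$ and $k_0$ with the following property. If $k\geq k_0$, $j\geq1$ and $0\leq e\leq2^{ck}$, then there is a nowhere zero $\sym_k^\pm$-equivariant map $V_{d,k}\to\Xi$.
\end{theorem}

\bigskip

By a \emph{mass} we mean a finite Borel measure on $\R^d$ for which all affine hyperplanes are null sets. An arrangement of $k$ hyperplanes \emph{equiparts} a mass if its $2^k$ orthants have equal measure. The Gr\"unbaum--Hadwiger--Ramos problem asks for the least dimension $\Delta(j,k)$ in which any $j$ masses have a common equipartition. It began with Gr\"unbaum's question about a single mass~\cite{Grunbaum}; see~\cite{BFHZ2018} for its history.

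Masses on the moment curve give the bound
\[
\Delta(j,k)\geq\Big\lceil\frac{2^k-1}{k}\,j\Big\rceil
\]
of Avis~\cite{Avis} and Ramos~\cite{Ramos}, and Ramos conjectured equality. Equality holds for $k=1$, for $k=2$ if $j$ is within one of a power of two, and for $k=3$ if $j\in\{1,2,4\}$; see~\cite{Hadwiger,Mani,BFHZ2016}. Kliem~\cite{Kliem} sharpened the upper bound of Mani-Levitska, Vre\'cica \& \v{Z}ivaljevi\'c~\cite{Mani} to
\[
\Delta(2^n+r,k)\leq2^{n+k-1}+r\quad(1\leq r\leq2^n),\qquad \Delta(1,k)\leq2^{k-2}+1\quad(k\geq 2)
\]
by counting Gray codes modulo $2$. His counts also show that the parity obstruction typically vanishes near the conjectured value. This leaves open whether higher obstructions take its place.

The conjecture was recently disproved. Sober\'on~\cite{Soberon} showed that $\Delta(1,4)=5$, and Frick~\cite{Frick} showed that $\Delta(4n-2,2)\geq6n-2$ for $n\geq2$. Both bounds exceed the conjectured value by one. For $k\geq5$ we know of no earlier improvement of the Avis--Ramos bound. Our main result is the following.

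\begin{theorem}\label{Thm:Main}
There are $c>0$ and $k_0$ such that for all $k\geq k_0$ and all $j\geq1$
\[
\Delta(j,k)\geq\frac{2^k-1}{k}\,j+2^{ck}.
\]
The masses showing this can be chosen with smooth positive densities.
\end{theorem}

\begin{corollary}\
\begin{enumerate}
\item For all large $k$ there is a single mass in dimension $\lfloor(2^k-1)/k+2^{ck}\rfloor-1$ that no $k$ hyperplanes equipart.
\item For all large $k$ there is no $j$ for which Ramos's formula is correct.
\item For no $j$ can the formula be repaired by adding a term that is subexponential in $k$.
\end{enumerate}
\end{corollary}

An equivariant map without zeros usually shows only that a proof scheme fails. Here it yields counterexamples: in Section~\ref{Sec:Reduction} we prove that the existence of such a map implies $\Delta(j,k)>d$, provided $e$ is at most a small multiple of $d/k^2$. This division of the work resembles the one for the topological Tverberg problem, where \"Ozaydin~\cite{Ozaydin} supplied the equivariant maps and Mabillard \& Wagner~\cite{MW} their geometric realization. The techniques are different. Our masses are perturbations of the Gaussian measure, an idea that we take from Sober\'on~\cite{Soberon}.

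Theorem~\ref{Thm:Map} is proved in Section~\ref{Sec:Euler}. We set aside a small part of $\Xi$ and show that the mod $2$ Euler class of the rest still vanishes. The part set aside then kills all higher obstructions. We use the full group $\sym_k^\pm$ throughout, as the test map of any mass has this symmetry.

The constant $c$ that the proof gives is very small. We do not determine the true size of the gap, and we decide no further case with small $k$.

\section{Vanishing Euler classes}\label{Sec:Euler}

Homology and cohomology have coefficients in $\F$ unless stated otherwise. We write $\Sph$ for the sphere spectrum and $H$ for the mod $2$ Eilenberg--Mac\,Lane spectrum. A vector bundle $W$ over $X$ has a \emph{stable Euler class}
\[
\eu(W)\colon X^{-W}\to X_+\to\Sph,
\]
where $X^{-W}$ is the Thom spectrum of $-W$. It is multiplicative in $W$. Its image $\bar\eu(W)\in H^0(X^{-W})$ is the Thom class times the top Stiefel--Whitney class, which we denote by $w(W)$. If $X$ is a finite complex with $\dim X<2\operatorname{rank}W-2$, then $W$ has a nowhere zero section if and only if $\eu(W)=0$; see~\cite[Part~II, \S4]{CJ}. We identify representations with their associated bundles.

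\subsection{Traces}

Let $A$ be the Steenrod algebra and $A(m)$ the subalgebra generated by $Sq^1,\dots,Sq^{2^m}$. Its dual is $\F[\xi_1,\dots,\xi_{m+1}]/(\xi_i^{2^{m+2-i}})$. Let $\Lambda\in A(m)$ be the nonzero element of top degree. It is annihilated on both sides by the augmentation ideal $A(m)^+$.

\begin{definition}
An element of an $A(m)$-module is \emph{invariant} if $A(m)^+$ annihilates it, and it is a \emph{trace} if it lies in the image of $\Lambda$. A nonzero representation $W$ of a finite group $\Gamma$ is an \emph{$m$-trace} if $\bar\eu(W)\in H^0(B\Gamma^{-W})$ is a trace.
\end{definition}

Traces are invariant, and by the Cartan formula the product of an invariant and a trace is a trace.

Let $Y_m=\tau_{<2^m}\Sph$ be the Postnikov truncation. It is a commutative ring spectrum, and $Y_0=H\Z$. The next lemma rests on the fact that squaring doubles connectivity, which Jones~\cite{Jones} used to bound root invariants.

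\begin{lemma}\label{Lem:Lift}
The operation $\Lambda\colon\Sigma^{-|\Lambda|}H\to H$ factors through the natural map $\iota\colon Y_m\to H$.
\end{lemma}
\begin{proof}
Let $I_m$ be the image of $H_*Y_m$ in the dual Steenrod algebra $H_*H$; it is a subalgebra. We claim that for $a\in I_m$ both $Q_0a=a^2$ and the Dyer--Lashof operation $Q_1a$ lie in $I_{m+1}$.

Put $Y=Y_m$, let $F$ be the cofibre of $\Sph\to Y$, and let $\sigma$ be the sign representation of $C_2$. We work with Borel $C_2$-spectra. The spectrum $Y\wedge Y$ is obtained from $\Sph$ in two steps, with cofibres $C_{2+}\wedge F$ and $F\wedge F$. The map $\Sph\to Y_{m+1}\wedge S^\sigma$ given by the unit and by $S^0\subset S^\sigma$ is non-equivariantly null, so it extends over the first step. It extends over the second, because $F\wedge F$ has homotopy only in degrees $\geq2^{m+1}+2$ and $Y_{m+1}\wedge S^\sigma$ only in degrees $\leq2^{m+1}$. We obtain a map
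\[
T:=(Y\wedge Y\wedge S^{-\sigma})_{hC_2}\longrightarrow Y_{m+1}.
\]
Its class in $H^0(T)$ is that of the composite $T\to(Y\wedge Y)_{hC_2}\to(H\wedge H)_{hC_2}\to H$. Indeed, the two agree on $(S^{-\sigma})_{hC_2}$, and the cofibre of $(S^{-\sigma})_{hC_2}\to T$ has no homotopy in degrees $\leq0$. By the cofibre sequence $S^{-\sigma}\to S^0\to C_{2+}$, the image of $H_*T$ in $H_*((Y\wedge Y)_{hC_2})$ is the kernel of the transfer to $H_*(Y\wedge Y)$. This kernel contains the classes $e_i\otimes a\otimes a$ that define the $Q_i$. The claim follows.

Let $\zeta_i$ be the conjugate of $\xi_i$. We have $I_0=\F[\zeta_1^2,\zeta_2,\zeta_3,\dots]$, and $Q_1\zeta_i=\zeta_{i+1}$ by Steinberger~\cite[Ch.~III, Thm.~2.2]{BMMS}. By induction $I_m$ contains
\[
\F[\zeta_1^{2^{m+1}},\zeta_2^{2^m},\dots,\zeta_{m+1}^2,\zeta_{m+2},\dots],
\]
which is the dual of $A/A\cdot A(m)^+$. So $\theta\iota=0$ in $H^*Y_m$ implies $\theta\in A\cdot A(m)^+$, and hence $\theta\Lambda=0$. Therefore $\theta\iota\mapsto\theta\Lambda$ is a well-defined $A$-linear map $A\iota\to A$. It extends to $H^*Y_m$, as $A$ is self-injective among bounded below graded modules~\cite{MP}. By Margolis~\cite{Margolis}, for $Y$ bounded below and of finite type, every $A$-linear map $H^*Y\to A$ is induced by a map from a suspension of $H$ to $Y$.
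\end{proof}

\begin{proposition}\label{Prop:Kill}
Let $\Gamma$ be a group of order dividing $2^a$, and let $X$ be the base of a principal $\Gamma$-bundle and a finite complex. Suppose that a representation $W$ contains $W_0\oplus W_1\oplus\dots\oplus W_N$, where $N=(a+1)2^m$, the $W_1,\dots,W_N$ are $m$-traces, and $w(W_0)=0$ in $H^*(X)$. If $\dim X-\dim W<2^m$, then $\eu(W)=0$ over $X$.
\end{proposition}
\begin{proof}
As $X^{-W}$ has dimension less than $2^m$, we may compute in $Y_m$-cohomology. Let $\tilde\Lambda$ be the lift from Lemma~\ref{Lem:Lift}. For $i\geq1$ write $\bar\eu(W_i)=\Lambda t_i$ and
\[
\eu(W_i)=\tilde\Lambda\circ t_i+b_i\in Y_m^0(X^{-W_i}).
\]
Then $b_i$ vanishes in mod $2$ cohomology. The product of $\tilde\Lambda\circ t_i$ and $\eu(W_0)$ factors through $t_i\wedge\eu(W_0)$. This map into a suspension of $H\wedge\Sph$ is the class $t_i\times\bar\eu(W_0)=0$. Hence $\eu(W)$ is a multiple of $b_1\cdots b_N$.

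The image of $b_i$ in integral cohomology is divisible by $2$. It is killed by $2^a$, since $\tilde\Lambda$ is killed by $2$ and, by transfer, the integral Euler class is killed by $|\Gamma|$. So a product of $a+1$ of the $b_i$ vanishes integrally, and therefore lifts to $\tau_{\geq1}Y_m$. A product of $2^m$ such classes factors through a spectrum with homotopy only in degrees $\geq2^m$, so it is zero.
\end{proof}

\subsection{Finding traces}

Let $P_l$ be the standard Sylow $2$-subgroup of $\sym_l$, a product of iterated wreath products acting on consecutive intervals of decreasing length. It has order less than $2^l$. If $b$ is a power of two, then $P_l$ permutes the first $\lfloor l/b\rfloor$ intervals of length $b$ through $P_{\lfloor l/b\rfloor}$. Put $\Gamma_l=(\Z/2)^l\rtimes P_l\subset O(l)$. The aim of this subsection is the following.

\begin{proposition}\label{Prop:Traces}
There is $c_1>0$ such that for large $l$ and $m=\lfloor c_1l\rfloor$ the $\Gamma_l$-representation $U_l$ contains a direct sum of $4^m$ $m$-traces.
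\end{proposition}

Each character of $(\Z/2)^l$ occurs only once in $U_l$, so we cannot use powers of an Euler class. We will use products of many different ones. The first two lemmas reduce the problem to polynomial rings. Let $\Gamma\subset O(l)$ be finite, $l\geq2$, and $R=H^*(B\Gamma)$.

\begin{lemma}\label{Lem:Koszul}
Let $\phi_1,\dots,\phi_s\in R$ be traces, and let $W_0,\dots,W_s$ be nonzero representations with $w(W_i)\in(\phi_1,\dots,\phi_s)$. Then $W=W_0\oplus\dots\oplus W_s$ is an $m$-trace.
\end{lemma}
\begin{proof}
Let $\hat H^*$ denote Tate cohomology over $A(m)$. It vanishes on bounded complexes of free modules, and $\hat H^0$ of a module is its invariants modulo its traces. Let $K$ be a bounded complex of $R$-modules with an $A(m)$-action satisfying the Cartan formula. Multiplication by $\phi=\Lambda t$ factors as
\[
K\to A(m)\otimes K\to K,\qquad x\mapsto\Lambda\otimes x,\quad\theta\otimes x\mapsto(\theta t)x,
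\]
and the middle complex, with the diagonal action, is free. So $\phi$ acts as zero on $\hat H^*(K)$, and $K\to\operatorname{cone}(\phi)$ is injective on $\hat H^*$.

For a representation $W'$ put $R_{W'}=H^*(B\Gamma^{-W'})$, and let $K_{W'}$ be its Koszul complex with respect to $\phi_1,\dots,\phi_s$. By iteration, $\hat H^*(R_W)\to\hat H^*(K_W)$ is injective. Multiplication by $\bar\eu(W_i)$ is an $A(m)$-linear chain map $K_{W'}\to K_{W'\oplus W_i}$. It is zero on homology, since $(\phi_1,\dots,\phi_s)$ annihilates Koszul homology. The hypercohomology filtration of $\hat H^*(K_{W'})$ has $s+1$ layers, so the composite of these $s+1$ maps is zero on $\hat H^*$. Applying it to $1$ shows that $\bar\eu(W)$ vanishes in $\hat H^0(K_W)$, and hence in $\hat H^0(R_W)$.
\end{proof}

From now on $E$ denotes an elementary abelian $2$-group. The next lemma uses the filtration of Duflot~\cite{Duflot}; compare~\cite{Symonds}.

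\begin{lemma}\label{Lem:Duflot}
Let $\mathfrak b\subset R$ be an ideal and $f_1,\dots,f_{l^3}\in R$. Suppose that for all $E\subset\Gamma$ each $f_i|_E$ lies in the ideal generated by $\mathfrak b|_E$. Then $f_1\cdots f_{l^3}\in\mathfrak b$.
\end{lemma}
\begin{proof}
The diagonal subgroup $D\subset O(l)$ acts on $Z=\Gamma\backslash O(l)$. The ring $R'=H_D^*(Z)$ is the cohomology of the flag bundle of $\R^l$ over $B\Gamma$, so it is a free $R$-module with $1$ in a basis. It suffices to show that the product maps $R'$ into $\mathfrak bR'$.

Let $Z_i$ be the open set of points with stabilizer of rank at most $i$. Then $Z_i\setminus Z_{i-1}$ is a disjoint union of closed $D$-submanifolds $Z'$, each with a constant stabilizer $E$ and with $Z'/D$ connected. We have $H_D^*(Z')=H^*(BE)\otimes H^*(Z'/D)$. The Euler class of the normal bundle of $Z'$ restricts to a product of nontrivial characters of $E$, so it is not a zero divisor. Hence the Gysin sequences of the pairs $(Z_i,Z_{i-1})$ are short exact, and they filter $R'$ with quotients that are sums of the $H_D^*(Z')$.

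Refine this filtration by the degree in $H^*(Z'/D)$. We get at most $(l+1)(\binom l2+1)\leq l^3$ layers. Each is a sum of modules $H^*(BE)$, on which $R$ acts by restriction to a conjugate of $E$ in $\Gamma$. So each $f_i$ maps every term of the filtration into the next one plus $\mathfrak bR'$.
\end{proof}

Now let $\Gamma=\Gamma_l$ and $n=m+1\leq l$, and put
\[
q=2^{2n+2},\qquad\delta=q\,(2^n+nl),\qquad s=\binom ln.
\]

\begin{definition}
Let $x_1,\dots,x_l\in H^1(BE)$ be the characters of $E\subset\Gamma_l$ on $\R^l$. We call $E$ \emph{degenerate} if the characters that occur exactly once span a space of dimension less than $n$. A representation of $\Gamma_l$ is a \emph{block} if every degenerate $E$ fixes a nonzero vector in it.
\end{definition}

The role of the Dickson invariants in the next proof goes back to Mitchell~\cite{Mitchell}.

\begin{lemma}\label{Lem:Blocks}
A direct sum of $(s+1)l^4\delta$ blocks is an $m$-trace.
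\end{lemma}
\begin{proof}
In $B=\F[y_1,\dots,y_n]=H^*(B(\Z/2)^n)$ consider $\mathfrak d=\det(y_a^{2^i})_{1\leq a\leq n,\,0\leq i<n}$, the product of all nonzero linear forms. The coaction of the dual of $A(m)$ is $\psi(y_a)=y_a+\sum_{i=1}^ny_a^{2^i}\xi_i$. In particular, all $2^n$-th powers are invariant. By Cramer's rule $\mathfrak d^2\xi_i\in B\cdot\psi(B)$. The top monomial $\omega$ in the $\xi_i$ has fewer than $2^{n+1}$ factors, so $\mathfrak d^{2^{n+2}}\omega=\sum_\alpha r_\alpha\psi(t_\alpha)$ for some $r_\alpha,t_\alpha\in B$. Comparing coefficients of $\omega$ gives $\mathfrak d^{2^{n+2}}=\sum_\alpha r_\alpha\Lambda t_\alpha$. Taking $2^n$-th powers shows that $\mathfrak d^q$ is a trace, and so is $(\mathfrak dz)^q$ for every $z\in B$.

The map
\[
\Sigma\colon B\to H^*(BO(l))=\F[x_1,\dots,x_l]^{\sym_l},\qquad \Sigma(z)=\sum_{(i_1,\dots,i_n)\in[l]^n}z(x_{i_1},\dots,x_{i_n}),
\]
is $A$-linear and commutes with squaring. So for $\mathbf a\in\{0,\dots,l-1\}^n$ the class $\phi_{\mathbf a}=\Sigma(\mathfrak d\,y^{\mathbf a})^q$ is a trace. Now $\Sigma(\mathfrak d\,y^{\mathbf a})$ is a determinant of power sums that is alternating in $\mathbf a$. Hence the $\phi_{\mathbf a}$ generate an ideal $\mathfrak b\subset R$ that is generated by $s$ traces.

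Fix $E\subset\Gamma_l$. For $J=\{i_1,\dots,i_n\}\subset[l]$, the polynomial $\prod_a\prod_{i\neq i_a}(y_a+x_i)$ is an $H^*(BE)$-linear combination of the $y^{\mathbf a}$. The same combination of the $\Sigma(\mathfrak d\,y^{\mathbf a})|_E$ equals
\[
g_J=\mathfrak d(x_{i_1},\dots,x_{i_n})\prod_{a=1}^n\prod_{i\neq i_a}(x_{i_a}+x_i).
\]
So the ideal $I$ generated by all $g_J^q$ lies in $\mathfrak b|_E\cdot H^*(BE)$. Each $g_J^q$ is a product of at most $\delta$ linear forms, and a subgroup $E'\subset E$ is degenerate exactly if all $g_J$ vanish on it.

Let $v$ be a valuation that is nonnegative on $H^*(BE)$, and let $\mu=\min_Jv(g_J^q)\in[0,\infty]$. The linear forms of value at least $\mu/\delta$ are the annihilator of a subgroup $E'$. Every $g_J$ has such a factor, so $E'$ is degenerate. Therefore $w(W)|_E$ has such a factor for every block $W$. By the valuative criterion, a product of $\delta$ such classes lies in the integral closure $\bar I$. The Brian\c{c}on--Skoda theorem~\cite{LS} states that $\bar I^{\,l}\subset I$ in a regular ring of dimension at most $l$. So the top class of a sum of $l\delta$ blocks restricts into $I$, for every $E$.

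By Lemma~\ref{Lem:Duflot} the top class of a sum of $l^4\delta$ blocks lies in $\mathfrak b$. Lemma~\ref{Lem:Koszul} completes the proof.
\end{proof}

To find blocks we need a supply of fixed vectors. Let $E\subset\sym_l^\pm$. It acts on $[l]$, and on the coordinate of each fixed index $i$ it acts by a character $x_i$. Call $S\subset[l]$ \emph{even for $E$} if it meets every nontrivial orbit in an even number of points and $\sum x_i=0$, where the sum is over the fixed indices in $S$.

\begin{lemma}\label{Lem:Even}
If $S\neq\emptyset$ is even for $E$, then $E$ fixes a nonzero vector in the span of the $\chi_{gS}$, $g\in E$.
\end{lemma}
\begin{proof}
It suffices to show that every $g\in E$ with $gS=S$ fixes $\chi_S$. On a nontrivial orbit, $g$ either fixes all indices or none. In the first case its signs are constant on the orbit, as $E$ is abelian. In the second case they agree within each $2$-cycle, as $g^2=1$. Either way the orbit contributes the sign $+1$. The fixed indices together also contribute $+1$.
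\end{proof}

\begin{lemma}\label{Lem:Orbits}
Let $b=2^{16}$ and $n\leq l/(4b)$. If $E\subset\Gamma_l$ is degenerate, then the sets that are even for $E$ meet at least $2^{l/(2b)}$ orbits of $P_l$.
\end{lemma}
\begin{proof}
Split every nontrivial orbit into pairs, and pair up fixed indices with equal characters as far as possible. Let $t$ be the number of pairs. The unpaired indices have distinct characters. At most $2t$ of these characters occur a second time in $\R^l$. The others span a space of dimension less than $n$; choose a basis of it, indexed by $I_0$. We call the pairs \emph{atoms}, and also the singletons $\{i\}$ for the unpaired $i\notin I_0$ whose character occurs once. There are at least $t+\max(0,l-4t-n)\geq(l-n)/4$ atoms. Every union of atoms can be made even by adding a subset of $I_0$.

Cut $[l]$ into consecutive boxes of length $b$ and a shorter remainder. Assign to a set the vector of the sizes of its intersections with the boxes. Mark each box independently with probability $\frac12$. An atom meets exactly one marked box with probability $\frac12$, so for some marking this holds for at least $(l-n)/8$ atoms. If $n_T\leq b$ of them meet the marked box $T$, then their unions give at least
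\[
\prod_T(n_T+1)\geq(b+1)^{(l-n)/(8b)}\geq2^{2(l-n)/b}
\]
different vectors. Adding subsets of $I_0$ costs a factor of at most $2^n$. The group $P_l$ permutes the boxes through a group of order at most $2^{l/b}$. At least $2^{l/b-2n}$ orbits remain.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Traces}]
If $c_1$ is small and $l$ is large, then $n\leq l/(4b)$ and $\kappa:=4^m(s+1)l^4\delta\leq2^{l/(4b)}$. Colour the $P_l$-orbits of nonempty subsets of $[l]$ independently and uniformly with $\kappa$ colours. This splits $U_l$ into $\kappa$ subrepresentations. There are at most $|\Gamma_l|^l\leq4^{l^2}$ elementary abelian subgroups. By Lemmas~\ref{Lem:Even} and~\ref{Lem:Orbits}, the probability that some summand is not a block is at most
\[
4^{l^2}\kappa\exp\big(-(2^{l/(2b)}-1)/\kappa\big)<1.
\]
Now apply Lemma~\ref{Lem:Blocks}.
\end{proof}

\subsection{The mod 2 Euler class}

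The product of all nonzero linear forms over $\F$ has a high power of some variable in each of its monomials. We need that much of this survives the removal of few factors.

\begin{lemma}\label{Lem:Dickson}
Let $\mathcal L$ be a set of at most $2^p$ nonzero linear forms in $\F[x_1,\dots,x_n]$, and let $g$ be the product of all other nonzero linear forms. Let $Q=2^a$, where $p\leq a\leq n$ and $2^{n-a}>p+n-a+1$. Then $g\in(x_1^Q,\dots,x_n^Q)$.
\end{lemma}
\begin{proof}
Let $\mathcal C$ be the $a$-th iterate of the Cartier operator on top-degree forms, viewed as an additive map of $\F(x_1,\dots,x_n)$. It does not depend on the basis $\beta_0,\dots,\beta_{n-1}$ of linear forms. It sends a Laurent monomial $\prod\beta_i^{E_i}$ to $\prod\beta_i^{G_i-1}$ if all $G_i=(E_i+1)/Q$ are integers, and to zero otherwise. If $g$ had a monomial with all exponents below $Q$, then $\mathcal C(gh)=1$ for some monomial $h$ with $\deg gh=n(Q-1)$.

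By partial fractions, $1/\prod\mathcal L$ is a sum of terms $\prod\beta_i^{-n_i}$, for various bases, with $n_i\geq0$ and $\sum n_i=|\mathcal L|$. In every basis the product of all nonzero linear forms is $\det(\beta_i^{2^{i'}})$. Hence $gh$ is a sum of Laurent monomials of degree $n(Q-1)$ which, after reordering the basis, satisfy $E_i\geq2^i-2^p$. Suppose that $\mathcal C$ does not kill one of them. Then $G_i\geq0$ for all $i$, $G_i\geq1$ for $i\geq p$, and $G_i\geq2^{i-a}$ for $i\geq a$. This gives $n=\sum G_i\geq a-p+2^{n-a}-1>n$, a contradiction.
\end{proof}

Put $l=\lfloor k/64\rfloor$, and call the first $l$ intervals of length $64$ in $[k]$ \emph{cells}. The group $\Gamma_k$ permutes the monomials of the cells up to sign, which defines a homomorphism $\Gamma_k\to\Gamma_l$. The $\chi_S\in U_k^{\geq3}$ for which $S$ is a union of cells span the pullback of $U_l$. The other basis vectors of $\Xi$ span a subrepresentation $\Xi_0$, so that $\Xi=U_l\oplus\Xi_0$.

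\begin{proposition}\label{Prop:Mod2}
If $k$ is large and $e\leq2^k$, then $w(\Xi_0)=0$ in $H^*(V_{d,k}/\Gamma_k)$.
\end{proposition}
\begin{proof}
The class is pulled back from $((S^{d-1})^k)_{h\Gamma_k}=((\R P^{d-1})^k)_{hP_k}$, and we show that it vanishes there. For any space $Z$, the cohomology of $(Z\times Z)_{hC_2}$ injects into the sum of those of $Z\times Z$ and $BC_2\times Z$; see~\cite[\S3]{Quillen}. By induction and the K\"unneth theorem, it suffices to restrict to the spaces $BE_0\times(\R P^{d-1})^{\mathcal O}$. Here $E_0\subset P_k$ is elementary abelian and $\mathcal O$ is its set of orbits. Over such a space the structure group reduces to $E=E_0\times(\Z/2)^{\mathcal O}$.

If $E_0$ moves at least four indices, then some set of size four is even for $E$. By Lemma~\ref{Lem:Even} the bundle $\Xi_0$ has a trivial summand.

Otherwise choose $n=k-2$ fixed indices. Their characters satisfy $x_i^d=0$. Let $\mathcal L$ consist of the forms $\sum_{i\in S}x_i$ in these characters with $|S|\leq2$ or with $S$ a union of cells. Then $|\mathcal L|\leq2^p$ for $p=l+1$, and $w(\Xi_0)$ is a multiple of $g^j$, with $g$ as in Lemma~\ref{Lem:Dickson}. Let $Q=2^a$ be the least power of two that is at least $2^{k+2}/k$. Then $k/32<2^{n-a}\leq k/16$, so the lemma applies for large $k$. If $j'$ is the largest power of two not exceeding $j$, then $j'Q\geq j2^{k+1}/k\geq d$. Hence $g^{j'}=0$.
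\end{proof}

\subsection{Proof of Theorem~\ref{Thm:Map}}

Let $m=\lfloor c_1l\rfloor$ and $0<c<\min(c_1/64,1/2)$. For large $k$ we have $e<2^m$ and $(2k+1)2^m\leq4^m$, and we are in the stable range. So we must show that $\eu(\Xi)=0$ over $V_{d,k}/\sym_k^\pm$.

By transfer, it suffices to show this over $V_{d,k}/\Gamma$ for a Sylow $p$-subgroup $\Gamma$, for every prime $p$. For odd $p$ we may take $\Gamma\subset\sym_k$, which fixes $\chi_{[k]}$. For $p=2$ we take $\Gamma=\Gamma_k$, whose order divides $2^{2k}$. Pullbacks of $m$-traces are $m$-traces. So by Propositions~\ref{Prop:Traces} and~\ref{Prop:Mod2}, we can apply Proposition~\ref{Prop:Kill} with $W_0=\Xi_0$. \qed

\section{Reduction to equivariant maps}\label{Sec:Reduction}

In this section we prove the following converse to the test map scheme.

\begin{proposition}\label{Prop:Reduction}
Let $k\geq7$, $e\geq0$ and $d\geq100k^2(e+2k)$. If there is a nowhere zero $\sym_k^\pm$-equivariant map $V_{d,k}\to\Xi$, then there are $j$ masses on $\R^d$ with smooth positive densities and without a common equipartition.
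\end{proposition}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
Take $c\leq\frac12$ as in Theorem~\ref{Thm:Map} and $d=\lfloor((2^k-1)j+2^{ck})/k\rfloor$. For large $k$ both Theorem~\ref{Thm:Map} and Proposition~\ref{Prop:Reduction} apply. Projection shows that the equipartition property passes to higher dimensions, so $\Delta(j,k)\geq d+1>((2^k-1)j+2^{ck})/k$. Now decrease $c$.
\end{proof}

We keep the hypotheses of Proposition~\ref{Prop:Reduction}, and write $V=V_{d,k}$, $G=\sym_k^\pm$ and $N=\dim\Xi$. The coordinates of $\Xi$ are indexed by the pairs $(\nu,S)$ with $\nu\in[j]$ and $\emptyset\neq S\subseteq[k]$, where $|S|\geq3$ if $\nu=1$. We denote the basis vectors by $\chi_{\nu,S}$. For $v\in V$ let $\spn{v_S}$ be the span of the $v_i$ with $i\in S$, and $\spn v=\spn{v_{[k]}}$. From $(2^k-1)j\leq kd$ we get
\begin{equation}\label{Eq:Count}
j\,2^a\leq0.6\,ad\qquad\text{for }1\leq a\leq k-1.
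\end{equation}
For standard facts on semialgebraic sets we refer to~\cite{BCR}.

\subsection{Perturbed Gaussian measures}

Let $\gamma$ be the standard Gaussian measure on $\R^d$. A tuple $f=(f_1,\dots,f_j)$ in $L^2(\gamma)$ defines a continuous equivariant map $F_f\colon V\to\Xi$ by
\[
F_f(v)_{\nu,S}=\int f_\nu(x)\prod_{i\in S}\sgn(v_i\cdot x)\,d\gamma(x).
\]
In the uniform norm it depends continuously on $f$. For $j=1$ and $k=d=4$ the next lemma is the reduction of Sober\'on~\cite[\S2]{Soberon}, and the argument is his.

\begin{lemma}\label{Lem:Gauss}
If some $F_f$ has no zero, then the conclusion of Proposition~\ref{Prop:Reduction} holds.
\end{lemma}
\begin{proof}
We may assume that the $f_\nu$ are smooth and bounded. For small $\eps>0$ let $\mu_1=(1+\eps f_1)\gamma$, and let $\mu_\nu=\mu_1+\eps f_\nu\gamma$ for $\nu\geq2$. Consider hyperplanes $v_i\cdot x=b_i$ with $|v_i|=1$, and put $\sigma_S=\prod_{i\in S}\sgn(v_i\cdot x-b_i)$. They equipart a mass $\mu$ exactly if $\int\sigma_S\,d\mu=0$ for all $S\neq\emptyset$.

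Suppose that there are common equipartitions for a sequence $\eps\to0$. The equations for $\mu_1$ with $|S|\leq2$ give $b_i=O(\eps)$ and $v_i\cdot v_{i'}=O(\eps)$ for $i\neq i'$. Near zero, $\int\sigma_S\,d\gamma$ is a smooth function of these parameters. If $|S|\geq3$, it vanishes whenever only one parameter is nonzero, because one factor of $\sigma_S$ then has mean zero and is independent of the others. So it is $O(\eps^2)$, and $\int\sigma_Sf_1\,d\gamma=O(\eps)$. Also $\int\sigma_Sf_\nu\,d\gamma=0$ for $\nu\geq2$ and all $S\neq\emptyset$. A limit point of the frames is thus a zero of $F_f$.
\end{proof}

For a polynomial $p$ on $\R^d$ define the polynomial $f_p$ by $f_p\gamma=p(-\partial)\gamma$. Every polynomial arises in this way, and polynomials are dense in $L^2(\gamma)$. For a tuple $\mathbf p=(p_1,\dots,p_j)$ we write $F_{\mathbf p}$ for the corresponding map. Integrating over the directions orthogonal to $\spn{v_S}$ gives
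\[
F_{\mathbf p}(v)_{\nu,S}=\lambda_{|S|}\Big(p_\nu\big(\textstyle\sum_{i\in S}\xi_iv_i\big)\Big),\qquad
\lambda_r(q):=\int_{\R^r}\prod_{i=1}^r\sgn(x_i)\;q(-\partial)\gamma .
\]
Thus $F_{\mathbf p}$ is a polynomial map, and its coordinate $(\nu,S)$ at $v$ depends only on the restriction of $p_\nu$ to $\spn{v_S}$.

\begin{lemma}\label{Lem:Independent}
For every polynomial $h$ there is a finite-dimensional space $\mathcal P$ of multiples of $h$ with the following property. Take at most $2^{k+1}$ pairs $(v,S)$ such that the spaces $\spn{v_S}$ are distinct and $h$ vanishes identically on none of them. Then the functionals $p\mapsto\lambda_{|S|}\big(p(\sum_{i\in S}\xi_iv_i)\big)$ are linearly independent on $\mathcal P$.
\end{lemma}
\begin{proof}
The functional $\lambda_r$ vanishes on no nonzero ideal $(q_0)$. Otherwise the tempered distribution $q_0(\partial)\prod\sgn(x_i)$ would annihilate all Hermite functions and so be zero. But its Fourier transform is a nonzero multiple of $q_0(\mathrm i\xi)/\prod\xi_i$ off the coordinate hyperplanes. For $q_0\neq0$ of bounded degree we can even achieve $\lambda_r(q_0q)\neq0$ with $q$ of bounded degree, since a decreasing chain of finite-dimensional spaces stabilizes.

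Order the given spaces by increasing dimension. For each of them, choose a product $\ell$ of fewer than $2^{k+1}$ linear forms that vanishes on the earlier spaces but not on this one. Then choose $q$ of bounded degree such that its functional is nonzero on $h\ell q$. The resulting matrix is triangular with nonzero diagonal.
\end{proof}

\subsection{Replacing one piece}

We will turn a given nowhere zero map into some $F_{\mathbf p}$ in finitely many steps. Fix a coordinate $(\nu,S)$ and let $r=|S|$. The coordinates $(\nu,S')$ with $|S'|>r$ are called \emph{free}. Errors in these will be removed in later steps.

Let $O\subset V$ be an open ball of radius $1/(8\sqrt k)$ for the metric $\max_i|v_i-v_i'|$. Its $G$-translates are disjoint. Let $t_0\geq0$ be a continuous semialgebraic function with support in $O$. We call the equivariant map $t$ that equals $t_0\chi_{\nu,S}$ on $O$ and vanishes outside $GO$ a \emph{piece}.

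\begin{lemma}\label{Lem:Step}
Let $s\colon V\to\Xi$ be continuous, semialgebraic, equivariant and nowhere zero, and let $t$ be a piece. Then $s-t+F_{\mathbf p}+z$ is nowhere zero for some $\mathbf p$ and some continuous semialgebraic equivariant map $z$ that has only free coordinates.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{Prop:Reduction} from Lemma~\ref{Lem:Step}]
By approximation and averaging we may start with a polynomial equivariant map $s$ without zeros. Throughout we write $s=F_{\mathbf p}+\rho$, at first with $\mathbf p=0$. For each $\nu$ we treat the sizes $r$ in increasing order.

By a partition of unity and a splitting into positive and negative parts, the coordinates $(\nu,S)$ of $\rho$ with $|S|=r$ form a finite sum of pieces. (A negative part becomes a positive one after changing the sign of one $v_i$, $i\in S$.) Lemma~\ref{Lem:Step} removes these pieces one at a time, and otherwise it changes $\rho$ only in free coordinates. In the end $\rho=0$, and Lemma~\ref{Lem:Gauss} applies.
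\end{proof}

It remains to prove Lemma~\ref{Lem:Step}. Let
\[
K=\{w\in O: s(w)=\tau t(w)\text{ for some }\tau\in[0,1]\}.
\]
This set is compact, and all zeros of $s-t$ lie in $GK$. On $K$ the coordinate $(\nu,S)$ of $s$ is positive and all others vanish. We will add a map whose coordinate $(\nu,S)$ is very large near $K$. Such a map necessarily affects distant frames as well. The point is to confine its values there to a set of small dimension.

Put $M=2k(e+2k)$. Let $\Sigma\subset\Xi$ be the set of all sums of $M$ vectors of the form
\[
\sum_{|S'|\leq r}\operatorname{Re}\Big(c_0\prod_{i\in S'}c_i\Big)\chi_{\nu,S'},\qquad c_0,\dots,c_k\in\mathbb C.
\]
It is semialgebraic, and $\dim\Sigma\leq2M(k+1)\leq d/20$. For $T\subseteq[k]$ let $\Sigma_T$ be the closure of the sum of $\Sigma$ and the span of the $\chi_{\nu,S'}$ with $S'\subseteq T$ and $|S'|=r$.

\begin{lemma}\label{Lem:Generic}
After adding to $s$ a small map of the form $F_{\mathbf p}+z$, we may assume the following. We have $\dim K\leq e+1$. There is a closed cone $D\subseteq\R^d$ containing $\spn w+\spn{w'}$ for all $w,w'\in K$, such that with $T(v)=\{i:v_i\in D\}$
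\begin{equation}\label{Eq:Generic}
(s-t)(v)\notin\Sigma_{T(v)}\quad\text{whenever }v\notin GK\text{ and }\spn v\cap\spn w\neq0\text{ for some }w\in K.
\end{equation}
\end{lemma}
\begin{proof}
All conditions below are semialgebraic, and they are affine in the perturbation. We show that the bad parameters form a set of lower dimension.

Take $\mathcal P$ from Lemma~\ref{Lem:Independent} with $h=1$, and add $F_{\mathbf p}$ with $\mathbf p\in\mathcal P^j$. For given $(w,\tau)$ the equation defining $K$ imposes $N$ independent conditions. So $\dim K\leq e+1$ for generic $\mathbf p$.

\smallskip
\emph{Case 1: $\binom kr\leq d/10$.} Take $D=\R^d$. The pairs $(w,v)$ with $v\notin Gw$ and $\dim(\spn v\cap\spn w)=a\geq1$ form a set of dimension at most $2(N+e)-a(d-2k)$. For such a pair consider the sets $S'$ for which $\spn{v_{S'}}$ is one of the $\spn{w_{S''}}$. There are at most $2^a$ of them. They form a group under symmetric difference, which is proper as $v\notin Gw$, so there are at most $2^{k-1}$ of them. By Lemma~\ref{Lem:Independent} and~\eqref{Eq:Count}, the map $\mathbf p\mapsto(F_{\mathbf p}(w),F_{\mathbf p}(v))$ has rank at least $2N-0.6\,ad$. Hence the $\mathbf p$ that violate~\eqref{Eq:Generic} form a set of dimension at most
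\[
\dim\mathcal P^j+2e+1+\frac d{20}+\frac d{10}-a(0.4\,d-2k)<\dim\mathcal P^j.
\]

\smallskip
\emph{Case 2: $\binom kr>d/10$.} Then $r<k$, and there are at least $\binom k{r+1}>d/(10k)$ free coordinates. Fix a small generic $\mathbf p$ as above, and with it $K$. Let $D$ be the Zariski closure of the union of all $\spn w+\spn{w'}$. It is the real zero set of a polynomial $h$, and $\dim D\leq2(e+1+k)\leq d/(50k^2)$.

We now perturb without changing $K$. Let $\psi(v)$ be the distance from $s(v)$ to the segment $[0,t(v)]$. This function has zero set $GK$. By the \L{}ojasiewicz inequality there is $L\geq1$ such that $|h|^L$ is at most a constant times $\psi(v)$ on the unit ball of $\spn v$. Take $\mathcal P$ from Lemma~\ref{Lem:Independent} for $h^L$. Let $\mathcal Z$ be a finite-dimensional space of polynomial equivariant maps into the free coordinates whose values span these coordinates at every point; it exists since $G$ acts freely. For small $(\mathbf p,z)\in\mathcal P^j\times\mathcal Z$ we have $|F_{\mathbf p}+\psi z|\leq\psi/2$. Adding this map to $s$ does not change $K$.

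Consider the $v$ in~\eqref{Eq:Generic} with $T(v)=T$. Suppose first that $T\neq[k]$. Then $|T|$ of the vectors $v_i$ lie in $D$, and in any case $\spn v\cap D\neq0$. So these $v$ form a set of codimension at least $\max(|T|,1)\,(d-k-\dim D)$. By Lemma~\ref{Lem:Independent}, the coordinates $(\nu',S')$ with $S'\not\subseteq T$ can be varied independently. There are at least $N-0.6\,|T|d$ of them, and the projection of $\Sigma_T$ to them has dimension at most $d/20$. Since
\[
e+\frac d{20}+0.6\,|T|d<\max(|T|,1)\,(d-k-\dim D),
\]
a generic perturbation works.

The $v$ with $T(v)=[k]$ form a set of dimension at most $k\dim D<d/(10k)$. The free coordinates vanish on $\Sigma_{[k]}$. As $\psi(v)>0$, a generic perturbation prevents those of $s-t$ from all vanishing at any such $v$.
\end{proof}

We may assume that $K\neq\emptyset$. Let $C$ be the set of unit vectors $u$ such that, for some $w\in K$,
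\[
u\in\spn{w_S}\qquad\text{and}\qquad u\cdot w_i\geq\frac1{2\sqrt r}\ \text{ for all }i\in S.
\]
It is compact and semialgebraic, of dimension at most $e+k$. By the choice of $O$,
\begin{equation}\label{Eq:Cone}
u\cdot v_i\geq\frac1{4\sqrt k}\qquad\text{for }u\in C,\ v\in O,\ i\in S.
\end{equation}
Let $0<\eta\leq1$. Call a nonempty set $S'$ \emph{light} for $v$ if $|S'|<r$, or if $|S'|=r$ and $\dist(v_i,D)\geq\eta$ for some $i\in S'$.

\begin{lemma}\label{Lem:Sparse}
For fixed $\eta$ and all small $\eps>0$ there is a finite set $\mathcal U\subset C$ such that:
\begin{enumerate}[\upshape(a)]
\item for each $w\in K$, some $u\in\mathcal U$ has $\dist(u,\spn{w_S})<\eps$;
\item for each $v\in V$, at most $M$ points of $\mathcal U$ lie within $2\eps$ of the union of the $\spn{v_{S'}}$ with $S'$ light for $v$.
\end{enumerate}
\end{lemma}
\begin{proof}
Implied constants may depend on everything except $\eps$ and the frames. Let $\mathcal N$ be a maximal $\eps/4$-separated subset of $C$. As $C$ is semialgebraic, $|\mathcal N|=O(\eps^{-(e+k)})$; see~\cite[Ch.~5]{YC}. Include each point of $\mathcal N$ in $\mathcal U$ independently with probability $\min(1,\eps^{r-3/2})$.

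For $w\in K$ the set $C$ contains a cap of fixed radius in the unit sphere of $\spn{w_S}$. So $\Omega(\eps^{1-r})$ points of $\mathcal N$ lie within $\eps/4$ of $\spn{w_S}$. The probability that none is chosen is at most $\exp(-\Omega(\eps^{-1/2}))$. A union bound over an $\eps/(4k)$-net of $K$ shows that (a) holds with probability tending to one.

We claim that for light $S'$ only $O(\eps^{2-r})$ points of $\mathcal N$ lie within $O(\eps)$ of $\spn{v_{S'}}$. This is clear if $|S'|<r$. Otherwise let $i\in S'$ with $\dist(v_i,D)\geq\eta$. Write such a point as $u=\alpha v_i+u'+O(\eps)$ with $u'\in\spn{v_{S'\setminus i}}$. As $u\in D$, we have $|u'|\geq\eta/2$; for $r=1$ this already proves the claim. Suppose that for two such points $u,\tilde u$ the directions of $u'$ and $\tilde u'$ differ by at most $\eps$. Then $u/|u'|-\tilde u/|\tilde u'|$ lies in $D$ and within $O(\eps)$ of the line through $v_i$. So it is $O(\eps)$, and hence $u-\tilde u=O(\eps)$. The directions lie in a sphere of dimension $r-2$, and the claim follows.

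Next we sort the frames into few types. Given $v$, project the points of $\mathcal N$ within $2\eps$ of $\spn v$ to $\spn v$. Choose at most $k$ of these points $u_a$ whose projections form a basis of maximal volume for the span of all the projections. Each of the points is then $\sum_ac_au_a+O(\eps)$ with $|c_a|\leq1$. The \emph{type} of $v$ consists of the $u_a$, the integers $\lfloor u_a\cdot v_i/\eps\rfloor$, and the family of light sets. There are $O(\eps^{-k(e+k)-k^2})=O(\eps^{-M/2})$ types.

Let $v$ and $v'$ have the same type, and let $u\in\mathcal N$ lie within $2\eps$ of $\spn{v'_{S'}}$. Then $u$ lies within $O(\eps)$ of $\spn v$, and $u\cdot v_i=u\cdot v_i'+O(\eps)$ for all $i$. So $u$ lies within $O(\eps)$ of $\spn{v_{S'}}$. By the claim, for each type a single set of $O(\eps^{2-r})$ points contains all points relevant to (b). More than $M$ of them are chosen with probability $O(\eps^{(M+1)/2})$. Summing over the types shows that (b) fails with probability $O(\eps^{1/2})$.
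\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lem:Step}]
Assume the conclusion of Lemma~\ref{Lem:Generic}. Let $g(y)=\int_0^y\exp(\tau^2/2)\,d\tau$. For a standard normal variable $x$, the mean of $\sgn(x)\exp(\mathrm iyx)$ is $\mathrm i\sqrt{2/\pi}\,\exp(-y^2/2)\,g(y)$. For a unit vector $u$ and $R\geq1$, take
\[
f_\nu(x)=\operatorname{Re}\big(\mathrm i^{-r}\exp(R^2\eps^2/2+\mathrm iR\,u\cdot x)\big),
\]
and let the other $f_{\nu'}$ be zero. Let $\Phi_u$ be $F_f$ with its free coordinates replaced by zero. For $|S'|\leq r$,
\[
\Phi_u(v)_{\nu,S'}=\operatorname{Re}\Big(\mathrm i^{-r}\exp\big(R^2(\eps^2-1)/2\big)\prod_{i\in S'}\mathrm i\sqrt{2/\pi}\;g(R\,u\cdot v_i)\Big).
\]
So $\Phi_u(v)$ is one of the vectors used to define $\Sigma$. From $|g(y)|\leq|y|\exp(y^2/2)$ we get
\begin{equation}\label{Eq:Small}
|\Phi_u(v)_{\nu,S'}|\leq R^k\exp\Big(\tfrac{R^2}2\big(\eps^2-\dist(u,\spn{v_{S'}})^2\big)\Big).
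\end{equation}
For $u\in C$ and $v\in O$ the coordinate $\Phi_u(v)_{\nu,S}$ is positive by~\eqref{Eq:Cone}. As $g(y)\geq(\exp(y^2/2)-1)/y$ for $y>0$, it tends to infinity with $R$, locally uniformly on the set where $\dist(u,\spn{v_S})<\eps$.

Put $\Phi=\sum_{u\in\mathcal U}\Phi_u$, with $\mathcal U$ from Lemma~\ref{Lem:Sparse}. It suffices to choose $\eta,\eps,R$ such that $s-t+\Phi$ has no zero; then we approximate $f_\nu$ by a polynomial. Fix an open neighbourhood $O'$ of $K$ with closure in $O$, such that $s_{\nu,S}>0$ on this closure.

\smallskip
\emph{Near $K$.} Fix $\eta$ and a small $\eps<1/(8\sqrt k)$. We claim that there is no zero in $O'$ for large $R$. If $S'\neq S$ and $|S'|\leq r$, then $S'$ misses some $i\in S$. So $\dist(u,\spn{v_{S'}})>2\eps$ for $u\in C$ and $v\in O$, by~\eqref{Eq:Cone}. By~\eqref{Eq:Small}, all coordinates of $\Phi$ except $(\nu,S)$ tend to zero uniformly on $O$. Suppose that there are zeros in $O'$ for a sequence $R\to\infty$, converging to $w$. Then $s(w)$ has only the coordinate $(\nu,S)$, and $0<s_{\nu,S}(w)\leq t_0(w)$. Hence $w\in K$. By Lemma~\ref{Lem:Sparse}(a), $\Phi_{\nu,S}$ tends to infinity uniformly near $w$, a contradiction.

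\smallskip
\emph{Away from $K$.} For each $n\geq1$ let $\eta=1/n$ and choose a small $\eps\leq1/n$. Choose $R$ so large that there is no zero in $GO'$, and such that the coordinates $\Phi_u(v)_{\nu,S'}$ with $\dist(u,\spn{v_{S'}})>2\eps$ have total absolute value at most $1/n$ for every $v$. Suppose that for every $n$ there is a zero $v^n$. Passing to a subsequence, $v^n\to v\notin GO'$, and so $v\notin GK$.

By Lemma~\ref{Lem:Sparse}(b), in the light coordinates $\Phi(v^n)$ is within $1/n$ of a sum of at most $M$ of the $\Phi_u(v^n)$. For large $n$, every set of size $r$ that is not light for $v^n$ is contained in $T(v)$. Hence $(s-t)(v^n)=-\Phi(v^n)$ is within $1/n$ of $\Sigma_{T(v)}$, and $(s-t)(v)\in\Sigma_{T(v)}$. By~\eqref{Eq:Generic}, the space $\spn v$ misses the compact set $C$. But then $|\Phi(v^n)|\leq1/n$ for large $n$. So $(s-t)(v)=0$ and $v\in GK$, a contradiction.
\end{proof}

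\end{document}
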